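# Large-data scattering and global rough solutions for the focusing mass-critical generalized KdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Q$ be the soliton of $u_t+(u_{xx}+u^5)_x=0$. We prove that every $L^2$ solution with $\|u_0\|_2\le(3/4)^{1/4}\|Q\|_2\approx0.93\|Q\|_2$ is global and scatters. In the full range $\|u_0\|_2<\|Q\|_2$ we prove global well-posedness in $H^s$ for every $s>0$. Previously, scattering below the soliton mass was known for small data, and global well-posedness for $s>6/13$.

## 1. Introduction

We study real solutions of
$$u_t+(u_{xx}+u^5)_x=0,\qquad u(0)=u_0,\qquad x\in\mathbb R.\tag{1.1}$$
The mass $M(u)=\int u^2$ and the energy $E(u)=\int(\frac12u_x^2-\frac16u^6)$ are conserved, and the scaling $u\mapsto\lambda^{1/2}u(\lambda^3t,\lambda x)$ preserves $M$. The soliton $Q(x-t)$, where $Q=3^{1/4}\operatorname{sech}^{1/2}(2x)$, has mass $\sqrt3\pi/2$. The sharp Gagliardo–Nirenberg inequality [We] gives
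$$E(f)\ge\tfrac12\big(1-M(f)^2/M(Q)^2\big)\|f_x\|_2^2.\tag{1.2}$$

The central conjecture is that every $L^2$ solution with $M(u)<M(Q)$ is global and scatters ([KKSV, Conjecture 1.4], [DG, Conjecture 1.2]).

### Previous results

To my knowledge, the best results toward it are the following.

* Kenig, Ponce and Vega [KPV] proved local well-posedness for $s\ge0$, and scattering for sufficiently small mass.
* For $M(u)<M(Q)$, global well-posedness in $H^s$ was proved for $s>3/4$ by Fonseca, Linares and Ponce [FLP], for $s>3/5$ by Farah [F], and for $s>6/13$ by Miao, Shao, Wu and Xu [MSWX]. The last paper asks for the least $s_0$ such that it holds for all $s>s_0$.
* Killip, Kwon, Shao and Vişan [KKSV] reduced the conjecture to the exclusion of almost periodic solutions.
* Dodson [D2] proved the defocusing analogue of the conjecture, using Tao's monotonicity formula [T].
* Dodson and Gavrus [DG] excluded solutions of mass below $M(Q)$ that stay close to the soliton. They identify the lack of a focusing analogue of Tao's formula as the obstacle in general.

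### New results

**Theorem A.** *Let $u_0\in L^2$ satisfy $M(u_0)\le\frac{\sqrt3}2M(Q)=\frac{3\pi}4$. Then the solution of (1.1) is global, $\|u\|_{L^5_xL^{10}_t(\mathbb R^2)}$ is bounded by an absolute constant, and there are $u_\pm\in L^2$ with*
$$\|u(t)-e^{-t\partial_x^3}u_\pm\|_2\to0\qquad(t\to\pm\infty).$$

**Theorem B.** *For every $s>0$, (1.1) is globally well-posed for $u_0\in H^s$ with $M(u_0)<M(Q)$. If $0<s<1$, then $\|u(t)\|_{H^s}\le C(u_0,s,\delta)\langle t\rangle^\delta$ for every $\delta>0$.*

Theorem B answers the question of [MSWX]: $s_0=0$, the scaling exponent. Its mass condition is sharp, since an $H^1$ solution of mass $M(Q)$ can blow up in finite time [MMR].

The full conjecture is not proved here. For masses between $\frac{\sqrt3}2M(Q)$ and $M(Q)$, we do not settle scattering, nor global existence at the endpoint $s=0$.

### Ideas and credit

The key to Theorem A is that Tao's functional is monotone for the *focusing* equation when $M\le3\pi/4$ (Proposition 3.1). We take the accumulated mass as the independent variable, so that the mass bound becomes a bound on the length of an interval. We then complete a square with a nonlocal multiplier and apply Wirtinger's inequalities.

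The functional is localized as in [D2, DM]. The use of Kato's identity [Ka] to obtain finite energy follows [D2]. The gain of regularity in the self-similar case is in the spirit of [KTV].

For Theorem B we show that frequencies above $N$ behave perturbatively for times $N^q$, with $q$ arbitrary. This combines a bilinear virial argument, as in [PV], with an induction on frequency, as in Dodson's long-time Strichartz estimates [D1]. Wang [Wa] has a related argument for the two-dimensional cubic Schrödinger equation.

## 2. Tools

Let $S(t)=e^{-t\partial_x^3}$. Frequencies $\lambda,\mu,\nu,N$ are dyadic. The projection $P_{\le\lambda}$ has symbol $\chi_0(\xi/\lambda)$, where $0\le\chi_0\le1$ is smooth and even, equals $1$ on $[-1,1]$, and is supported in $[-2,2]$. We write
$$u_{\le\lambda}=P_{\le\lambda}u,\qquad u_{>\lambda}=P_{>\lambda}u=u-u_{\le\lambda},\qquad u_\lambda=P_\lambda u=u_{\le\lambda}-u_{\le\lambda/2}.$$
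A *smooth* solution is one with values in $H^\infty$.

**Linear estimate** ([KPV]; [KKSV, Lemma 2.1]). On a time interval $J$ put
$$\|w\|_{Y(J)}=\|w\|_{L^\infty_tL^2_x}+\|w_x\|_{L^\infty_xL^2_t}+\||\partial_x|^{-1/4}w\|_{L^4_xL^\infty_t}+\||\partial_x|^{1/6}w\|_{L^6_{t,x}}+\|w\|_{L^5_xL^{10}_t}.$$
If $(\partial_t+\partial_x^3)w=F_x$ and $t_0\in J$, then
$$\|w\|_{Y(J)}\lesssim\|w(t_0)\|_2+\|F\|_{L^1_xL^2_t}.\tag{2.1}$$

**Local theory** ([KPV]; [KKSV, Theorems 1.3 and 3.1]).

1. Each $u_0\in L^2$ has a unique maximal solution, lying in $C_tL^2_x\cap L^5_xL^{10}_t$ on compact subintervals of its lifespan. If its total $L^5_xL^{10}_t$ norm is finite, it is global and scatters.
2. Suppose $u_n(0)\to u(0)$ in $L^2$, and $J\ni0$ is a compact interval in the lifespan of $u$. Then $u_n$ exists on $J$ for large $n$, and $u_n\to u$ in $L^5_xL^{10}_t$. By (2.1) and Bernstein's inequality, convergence also holds in $Y(J)$ and in $L^6(J\times\mathbb R)$.
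3. For $0<s\le1$ the problem is well-posed in $H^s$, on an interval whose length depends only on $\|u_0\|_{H^s}$. On it, the $L^5_xL^{10}_t$ norms of $u$ and $|\partial_x|^su$ are bounded in terms of $\|u_0\|_{H^s}$. Higher regularity persists.

In particular, by (1.2), $H^1$ solutions with $M<M(Q)$ are global and bounded in $H^1$.

**Local conservation laws** [T]. Define
$$e(u)=\tfrac12u_x^2-\tfrac16u^6,\qquad j(u)=3u_x^2-\tfrac53u^6,\qquad k(u)=\tfrac32u_{xx}^2-10u^4u_x^2+\tfrac12u^{10}.$$
Direct differentiation gives, for smooth solutions,
$$(\partial_t+\partial_x^3)u^2=\partial_xj(u),\qquad(\partial_t+\partial_x^3)e(u)=\partial_xk(u).\tag{2.2}$$

**Reduction to almost periodic solutions.** A maximal solution is *almost periodic* if
$$u(t,x)=h(t)^{-1/2}f_t\big((x-x(t))/h(t)\big),\tag{2.3}$$
where $h(t)>0$, $x(t)\in\mathbb R$, and all $f_t$ lie in a compact set $\mathcal K\subset L^2$.

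**Theorem 2.1** ([KKSV, Theorem 1.11] with [D1]). *Let $m<M(Q)$. If the $L^5_xL^{10}_t$ norms of solutions of mass at most $m$ are not uniformly bounded, then there is an almost periodic solution of mass $M_c\in(0,m]$.*

In [KKSV] this is conditional on global spacetime bounds for $-iv_t+v_{xx}=-\frac5{24}|v|^4v$ at masses up to $2M_c$. The ground state of that equation has mass $2\sqrt{6/5}\,M(Q)>2M_c$, so [D1] supplies the hypothesis. The factor $\sqrt{6/5}$ causes a loss only in the converse implication, from (1.1) to the Schrödinger equation.

## 3. A focusing monotonicity inequality

For real $f\in H^2$ set
$$\mathcal T(f)=M(f)\int k(f)\,dx-E(f)\int j(f)\,dx.$$

**Proposition 3.1.** *If $M(f)\le3\pi/4$, then $\mathcal T(f)\ge\frac1{324}\big(\int f^6\big)^2$.*

*Proof.* By density we may assume that $f$ is a nonzero polynomial times a Gaussian. Write $M=M(f)$.

**Step 1: the mass variable.** The map $\theta(x)=\frac2{\sqrt3}\int_{-\infty}^xf^2$ is a homeomorphism of $\mathbb R$ onto $(0,\ell)$, and a diffeomorphism away from finitely many points. Here $\ell=2M/\sqrt3$, so
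$$\pi^2/\ell^2\ge4/3.$$
A prime denotes $d/d\theta$. We write
$$\langle g\rangle=\frac1\ell\int_0^\ell g\,d\theta=\frac1M\int_{\mathbb R}gf^2\,dx,$$
and take variances and covariances with respect to this average.

Put $r=f^2/\sqrt3$ and $p=f_{xx}/f$. Then $r'=f_x/f$ and $r\in H^1_0(0,\ell)$. The functions $rr'=ff_x/\sqrt3$ and $rr'^2=f_x^2/\sqrt3$ are absolutely continuous, including at the zeros of $f$. They vanish at both endpoints, and
$$(rr')'=\tfrac12(p+r'^2),\qquad(rr'^2)'=pr'.\tag{3.1}$$

Define $A$ by $A'=r$ and $A(0)=-A(\ell)$, and let $B=\frac43A^2$. Set
$$a=\langle r'^2\rangle,\quad b=\langle r^2\rangle,\quad\beta=\langle B\rangle,\quad\Sigma=\langle r^2r'^2\rangle,\quad R=\langle r^4\rangle,\quad W=\langle r^2B\rangle.$$
Then $E(f)=\frac M2(a-b)$ and $\int j(f)=M(3a-5b)$. Hence $\mathcal T(f)=\frac32M^2\mathcal T_0$, where
$$\mathcal T_0=\langle p^2\rangle-20\Sigma+3R-(a-b)(a-\tfrac53b).\tag{3.2}$$

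**Step 2: completing a square.** Integration by parts and (3.1) give
$$\langle Ar'\rangle=-b,\qquad\langle Ar^2r'\rangle=-\tfrac13R,\qquad\langle ABr'\rangle=-3W,$$
$$\langle p\rangle=-a,\qquad\langle pr^2\rangle=-5\Sigma,\qquad\langle pAr'\rangle=-\Sigma,\qquad\langle pA^2\rangle=-\langle A^2r'^2\rangle+\tfrac43R.$$
Let $\zeta=\frac43Ar'+2r^2+\frac23B$. These identities yield
$$\begin{aligned}
2\langle p\zeta\rangle&=-\tfrac{68}3\Sigma-\tfrac{16}9\langle A^2r'^2\rangle+\tfrac{64}{27}R,\\
\langle\zeta^2\rangle&=\tfrac{16}9\langle A^2r'^2\rangle+\tfrac{20}9R-\tfrac83W+\tfrac49\langle B^2\rangle,\\
\langle p+\zeta\rangle&=-a+\tfrac23(b+\beta).
\end{aligned}$$
Inserting $\langle(p+\zeta)^2\rangle\ge\langle p+\zeta\rangle^2$ into (3.2), we obtain
$$\mathcal T_0\ge\tfrac83\Sigma-\tfrac{43}{27}R+\tfrac83W-\tfrac49\operatorname{Var}B+\tfrac43a(b-\beta)+\tfrac89b\beta-\tfrac{11}9b^2.\tag{3.3}$$

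**Step 3: Wirtinger's inequalities.** For $g\in H^1(0,\ell)$, Fourier series give
$$\langle g'^2\rangle\ge\tfrac43\langle g^2\rangle\quad\text{if }g(0)=-g(\ell),\qquad\langle g'^2\rangle\ge\tfrac{16}3\operatorname{Var}g\quad\text{if }g(0)=g(\ell).$$
Apply the first to $r$ and $A$, and the second to $B$ and $r^2+A^2=r^2+\frac34B$. This gives
$$a\ge\tfrac43b,\qquad b\ge\beta,\qquad W\ge\operatorname{Var}B,\qquad\Sigma-\tfrac23R+\tfrac34W\ge\tfrac43\operatorname{Var}(r^2+\tfrac34B).\tag{3.4}$$

Let $v_1=\operatorname{Var}r^2$, $v_2=\operatorname{Var}B$ and $v_{12}=\operatorname{Cov}(r^2,B)$. The last inequality in (3.4) implies
$$\tfrac83\Sigma-\tfrac{43}{27}R+\tfrac83W\ge\tfrac{32}9v_1+\tfrac{16}3v_{12}+2v_2+\tfrac5{27}R+\tfrac23W.$$
Also $R=v_1+b^2$, and $\frac23W=\frac12W+\frac16W\ge\frac12v_2+\frac16(v_{12}+b\beta)$. Thus (3.3) becomes
$$\mathcal T_0\ge\Big(\tfrac{101}{27}v_1+\tfrac{11}2v_{12}+\tfrac{37}{18}v_2\Big)+\Big(\tfrac43a-\tfrac{19}{18}b\Big)(b-\beta)+\tfrac1{54}b^2.$$

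The first term is nonnegative, because $v_{12}^2\le v_1v_2$ and $4\cdot\frac{101}{27}\cdot\frac{37}{18}>30.7>(\frac{11}2)^2$. The second is nonnegative by (3.4). Since $b=\frac1{3M}\int f^6$, the proposition follows. ∎

**Remark 3.2.** For $f=\sqrt{M/2}\operatorname{sech}x$ one computes $\mathcal T_0=\frac{16}{45}-\frac{248}{2835}M^2+\frac{44}{8505}M^4$. This is negative at $M^2=7<M(Q)^2$. So positivity of $\mathcal T$ cannot by itself prove the full conjecture.

## 4. Decay of finite-energy solutions

**Proposition 4.1.** *If $u$ is an $H^1$ solution with $M(u)\le3\pi/4$, then for $T\ge4$*
$$\int_0^T\!\!\int u^6\,dx\,dt\le C(\|u_0\|_{H^1})\,T^{7/8}.$$

*Proof.* Replacing $u_0$ by $P_{\le N}u_0$ and passing to the limit, we may assume that $u$ is smooth. Constants may depend on the uniform $H^1$ bound for $u$.

Let $L\ge2$. Choose a smooth $0\le\chi\le1$, equal to $1$ on $[-L,L]$ and supported in $[-L-1,L+1]$, with derivatives bounded independently of $L$. Put $\chi_\xi=\chi(\cdot-\xi)$. Define $\varphi$ by $\varphi(0)=0$ and
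$$\varphi'(x-y)=\frac1L\int\chi_\xi^2(x)\chi_\xi^2(y)\,d\xi.$$
Then $|\varphi|\lesssim L$, so
$$\mathcal I(t)=\iint\varphi(x-y)\,u^2(x)\,e(u)(y)\,dx\,dy$$
is $O(L)$. When we differentiate using (2.2), the two terms containing $\varphi'''$ cancel, leaving
$$\mathcal I'(t)=\frac1L\int\Big[\int\chi_\xi^2u^2\int\chi_\xi^2k(u)-\int\chi_\xi^2j(u)\int\chi_\xi^2e(u)\Big]d\xi.$$

For each density $d\in\{e,j,k\}$,
$$\Big|\int\chi_\xi^2d(u)-\int d(\chi_\xi u)\Big|\lesssim\int_{L\le|x-\xi|\le L+1}(u^2+u_x^2)\,dx.$$
Here we used $\|u\|_\infty\lesssim1$, and for $d=k$ we integrated the cross terms containing $u_xu_{xx}$ and $uu_{xx}$ by parts. The right side has integral $O(1)$ in $\xi$. Since $M(\chi_\xi u)\le3\pi/4$, Proposition 3.1 gives
$$\mathcal I'(t)\ge\frac1{324L}\int\|\chi_\xi u\|_6^{12}\,d\xi-\frac CL.$$

Let $|u(t)|$ attain its maximum at $x_0$. By the $H^1$ bound, $|u|\ge\frac12\|u\|_\infty$ for $|x-x_0|\le c\|u\|_\infty^2\le1$. So for $|\xi-x_0|\le L-1$,
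$$\|\chi_\xi u\|_6^6\gtrsim\|u\|_\infty^8\gtrsim\|u\|_6^{12}.$$
Hence $\int_0^T\|u\|_6^{24}\,dt\lesssim L+T/L$. Take $L=T^{1/2}$ and apply Hölder's inequality. ∎

## 5. Proof of Theorem A

**Proposition 5.1.** *Suppose there is an almost periodic solution of mass $m\in(0,M(Q))$. Then there are a global $H^1$ solution $v$ of mass $m$ and a constant $c>0$ such that $\int_0^T\!\int v^6\ge cT$ for all $T>0$.*

Propositions 4.1 and 5.1 exclude almost periodic solutions with mass in $(0,3\pi/4]$. Theorem A then follows from Theorem 2.1 and the local theory. It remains to prove Proposition 5.1.

Let $u$ satisfy (2.3). We may assume that all elements of $\mathcal K$ have mass $m$. By compactness and the local theory, there is $\delta>0$ such that all solutions with data in $\mathcal K$ exist on $[-\delta,\delta]$. They form a compact subset of $Y\cap L^6_{t,x}$ there.

Fix $t_0$ in the lifespan and write $h_n=h(t_n)$. Define $t_{n+1}=t_n+\delta h_n^3$ for $n\ge0$, and $t_{n-1}=t_n-\delta h_n^3$ for $n\le0$.

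A divergent sequence of translations and dilations tends weakly to zero. So if such transformations carry elements of $\mathcal K$ into a fixed compact subset of $L^2$, their parameters lie in a compact set. Together with scaling, this gives on $I_n=[t_n,t_{n+1}]$
$$h(t)\sim h_n,\quad|x(t)-x(t_n)|\lesssim h_n,\quad|I_n|\sim h_n^3,\quad\|u\|_{Y(I_n)}\lesssim1,\quad\int_{I_n}\!\int u^6\sim h_n.\tag{5.1}$$
Moreover $P_{>\lambda}\to0$ uniformly on compact subsets of $L^2$ and of $L^1_xL^2_t$. Thus (2.1) gives
$$\sup_n\ \sup_{\lambda\ge A/h_n}\|u_{>\lambda}\|_{Y(I_n)}\to0\qquad(A\to\infty).\tag{5.2}$$

We distinguish two cases according to the ratios
$$\frac{h_i+h_{i+1}+\dots+h_l}{h_i+h_l},\qquad i<l.\tag{5.3}$$

### Case 1: the ratios (5.3) are unbounded

By (5.1) there are intervals $J_n=[a_n,b_n]$ such that $X_n=\int_{J_n}\!\int u^6$ satisfies
$$h(a_n)+h(b_n)=o(X_n),\qquad h(t)+|x(t)-x(a_n)|\lesssim X_n\quad(t\in J_n).$$
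At $t=a_n$ and $t=b_n$, the mass in $\{|x-x(t)|>X_n\}$ tends to zero. Let $L_n/X_n\to\infty$ sufficiently slowly, and put
$$\varphi_n(x)=L_n\tanh\big((x-x(a_n))/L_n\big).$$
Then $\int|\varphi_n|u^2\lesssim X_n$ at both endpoints of $J_n$.

For smooth solutions, (2.2) gives Kato's identity
$$\frac d{dt}\int\varphi_nu^2=\int\big(\varphi_n'''u^2-3\varphi_n'u_x^2+\tfrac53\varphi_n'u^6\big).$$
We integrate it over $J_n$ and pass to $u$ by smooth approximation and lower semicontinuity. Since $|J_n|\lesssim X_n^3$ and $|\varphi_n'''|\lesssim X_n^{-2}$, we get
$$\int_{J_n}\!\int\varphi_n'u_x^2\le C_0X_n.$$

Let $s_n\in J_n$ maximize $t\mapsto\int_{a_n}^t\!\int(\varphi_n'u_x^2-2C_0u^6)$. The maximum is nonnegative, so $\int_{a_n}^{s_n}\!\int u^6\le X_n/2$. Hence
$$\int_{s_n}^{b_n}\!\!\int u^6\ge\frac{X_n}2,\qquad\int_{s_n}^t\!\int\varphi_n'u_x^2\le2C_0\int_{s_n}^t\!\int u^6\quad(s_n\le t\le b_n).\tag{5.4}$$

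Define
$$v_n(t,x)=h(s_n)^{1/2}u\big(s_n+h(s_n)^3t,\ x(s_n)+h(s_n)x\big),\qquad\tau_n=(b_n-s_n)/h(s_n)^3.$$
Along a subsequence, $v_n(0)\to v_0\in\mathcal K$. Let $v$ be the maximal solution with datum $v_0$, and let $T>0$ lie in its lifespan.

We claim that $\tau_n>T$ for large $n$. Otherwise $v_n(\tau_n)$ converges in $L^2$ along a subsequence, which forces $h(b_n)\sim h(s_n)$. Then (5.4) gives
$$X_n\le2h(s_n)\int_0^T\!\!\int v_n^6\lesssim h(b_n),$$
a contradiction.

The second inequality in (5.4) is scale invariant, and the rescaled weights $\varphi_n'$ tend to $1$ locally uniformly. Therefore
$$\int_0^T\!\!\int v_x^2\le2C_0\int_0^T\!\!\int v^6<\infty.$$
So $v(t)\in H^1$ for some $t$, and $v$ is a global $H^1$ solution. The last inequality now holds for every $T$. Since $\|v_x\|_2^2\ge2E(v)>0$, the proposition follows in this case.

### Case 2: the ratios (5.3) are bounded

We show that this case cannot occur.

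First, $\sum_{n\in\mathbb Z}h_n=\infty$, since otherwise (5.3) diverges as $i\to-\infty$ and $l\to\infty$. By the symmetry $u(t,x)\mapsto u(-t,-x)$, we may assume that $H_l=h_0+\dots+h_l\to\infty$. Then $H_l\lesssim h_l$ for large $l$, so $H_l\sim h_l$ grows geometrically.

Translate time so that $t_0=1$. By (5.1), $u$ exists on $[1,\infty)$, $h(t)\sim t^{1/3}$, and each $[T,2T]$ meets $O(1)$ intervals $I_n$. We will prove
$$\|u_x(t)\|_2\lesssim t^{-1/3}.\tag{5.5}$$
This contradicts (1.2) and the conservation of energy.

Let $\eta>0$ be small and $D=\eta^{-4}$. Implicit constants below do not depend on $\eta$. By (5.2) there is $A_0$ such that
$$\|u_{>\lambda}\|_{Y([T,D^3T])}\le\eta\qquad(T\ge1,\ \lambda\ge A_0T^{-1/3}).\tag{5.6}$$
For a given $T_*>1$ define
$$\gamma(A)=\sup\big\{\|u_{>\lambda}\|_{Y([T,T_*))}:1\le T<T_*,\ \lambda\ge AT^{-1/3}\big\},\qquad\gamma_0=\gamma(A_0).$$

Let $A\ge16A_0$ and $\lambda\ge AT^{-1/3}$. All norms are now taken on $[T,T_*)$. To estimate $u_\nu=P_\nu u_{>\nu/4}$ in $L^4_xL^\infty_t$, split time at $T_\nu=(4A_0/\nu)^3$. Times after $T_\nu$ contribute $O(\nu^{1/4}\gamma_0)$. If $T_\nu>T$, earlier times contribute $O(\nu^{1/4}(1+\log(T_\nu/T)))$ by (5.1). Summing in $\nu$,
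$$\|u_{\le\lambda/16}\|_{L^4_xL^\infty_t}^4\lesssim\lambda\gamma_0^4+A_0T^{-1/3}\le\lambda(\gamma_0^4+A_0/A).$$
Since $P_{>\lambda}(u_{\le\lambda/16}^5)=0$,
$$\begin{aligned}\|P_{>\lambda}(u^5)\|_{L^1_xL^2_t}&\lesssim\|u_{>\lambda/16}\|_{L^5_xL^{10}_t}^5+\|u_{\le\lambda/16}\|_{L^4_xL^\infty_t}^4\|u_{>\lambda/16}\|_{L^\infty_xL^2_t}\\&\lesssim(\gamma_0^4+A_0/A)\,\gamma(A/16).\end{aligned}\tag{5.7}$$

To bound $\gamma_0$, use (5.6) up to time $D^3T$. After that time, use (2.1) and (5.7) with $A=DA_0$. The result is
$$\gamma_0\lesssim\eta+(\gamma_0^4+\eta^4)\gamma_0.$$
By (5.6), $\gamma_0\le\eta$ when $T_*=2$, and doubling $T_*$ increases $\gamma_0$ by at most $\eta$. Induction therefore gives $\gamma_0\lesssim\eta$ for all $T_*$, and hence for $T_*=\infty$.

Now take $T_*=\infty$. Since $h(t)\to\infty$, we have $\|u_{>\lambda}(t)\|_2\to0$ for fixed $\lambda$. Apply (2.1) with initial time tending to infinity. Then (5.7) gives
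$$\gamma(A)\le C(\eta^4+A_0/A)\,\gamma(A/16).$$
Fix $\eta$ so small that the coefficient is at most $16^{-2}$ for large $A$. Then $\gamma(A)=O(A^{-2})$, that is, $\|u_{>\lambda}(t)\|_2=O((\lambda t^{1/3})^{-2})$. This implies (5.5), and completes the proofs of Proposition 5.1 and Theorem A. ∎

## 6. Proof of Theorem B

The case $s\ge1$ is classical. Fix $0<s<1$ and put $\sigma=s/4$. In this section $u$ is a smooth solution with $M(u)<M(Q)$, and $J$ is a compact interval on which
$$\|u(t)\|_{\dot H^s}\le1.\tag{6.1}$$
Constants may depend on $s$, but not on $u$ or $J$.

### 6.1. Linear estimates

We say that a function has *frequency $\lambda$* if its spatial Fourier transform is supported in $\lambda/2\le|\xi|\le2\lambda$. Define
$$\|w\|_{V(J)}=\sup_J\|w(t)\|_2+\sup_{t_0<\dots<t_n\text{ in }J}\Big(\sum_i\|S(-t_{i+1})w(t_{i+1})-S(-t_i)w(t_i)\|_2^2\Big)^{1/2}.$$
An *atom* is a function $\sum_i1_{J_i}(t)S(t)f_i$, with disjoint intervals $J_i\subset J$ and $\sum\|f_i\|_2^2\le1$.

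For a weight $W(t,x)\ge0$, let $[W]_\lambda$ be the least constant such that
$$\int_J\!\int W|S(t)f|^2\le[W]_\lambda\|f\|_2^2$$
for all real $f$ of frequency $\lambda$. It is subadditive in $W$ and invariant under spatial translations of $W$. By (2.1),
$$[W]_\lambda\lesssim\lambda^{-2}\|W\|_{L^1_xL^\infty_t}.\tag{6.2}$$

The next lemma is a standard transfer argument; compare [HHK].

**Lemma 6.1.** *Let $w\in C(J;L^2)$ have frequency $\lambda$.*

*(a) $\lambda^{-1/4}\|w\|_{L^4_xL^\infty_t}+\lambda^{1/6}\|w\|_{L^6_{t,x}}\lesssim\|w\|_V$.*

*(b) If $[W]_\lambda\le\kappa$, then $\|W^{1/2}w\|_{L^2_{t,x}}\lesssim\kappa^{1/2}\log(2+|J|\|W\|_\infty/\kappa)\|w\|_V$.*

*(c) If $(\partial_t+\partial_x^3)w=F\in L^1_tL^2_x$ and $t_0\in J$, then $\|w\|_V\le\|w(t_0)\|_2+2\sup_a|\int_J\!\int Fa|$, where $a$ runs over atoms of frequency $\lambda$.*

*Proof.* Part (c) is $\ell^2L^2$ duality.

For (a) and (b), normalize $\|w\|_V=1$. Stop each time $S(-t)w(t)$ has moved a distance $2^{-n}$. This produces a piecewise free solution with at most $4^n+1$ pieces, within $2^{-n}$ of $w$ in $L^\infty_tL^2_x$. Taking differences, $w=\sum_{n\ge0}d_n$, where $d_n$ consists of $O(4^n)$ free pieces, each of norm $O(2^{-n})$.

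Summing fourth or sixth powers over the pieces bounds the left side of (a) for $d_n$ by $O(2^{-n/2})$. Also
$$\|W^{1/2}d_n\|_{L^2_{t,x}}\lesssim\min\big(\kappa^{1/2},\ 2^{-n}(|J|\|W\|_\infty)^{1/2}\big).$$
Sum in $n$. ∎

### 6.2. Flux through a frequency

For $N\ge1$ define
$$Z(N,J)=\sum_{\lambda>N}\lambda^\sigma\|u_\lambda\|_{V(J)},$$
$$X(N,J)=N\sup_y\int_J\!\int\big[u_{\le N}(t,x+y)^4+u_{>N}(t,x)^4\big]u_{>N}(t,x)^2\,dx\,dt.$$
Both are subadditive under subdivision of $J$.

**Lemma 6.2.** *There is an absolute dyadic constant $C_1\ge2$ such that*
$$|E(u_{\le32N}(t))-E(u_{\le32N}(t'))|\lesssim N^2X(N,J)\qquad(t,t'\in J),\tag{6.3}$$
$$[u_{\le N}^2]_\lambda\lesssim\lambda^{-2}(1+X(N,J))\qquad(\lambda\ge C_1N).\tag{6.4}$$

*Proof.* Write $v=u_{\le N}$, $z=u_{>N}$, $P=P_{\le32N}$, $U=Pu=v+Pz$ and $X=X(N,J)$. Then
$$U_t+(U_{xx}+U^5)_x=-G_x,\qquad G=P(u^5)-U^5.$$
Since $P(v^5)=v^5$, we have $G=G_1+G_2$, where
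$$G_1=5\big(P(v^4z)-v^4Pz\big)$$
and each term of $G_2$ is at least quadratic in $z$. Both have Fourier support in $|\xi|\lesssim N$. The transform of $G_1$ vanishes for $|\xi|<24N$, because both occurrences of $P$ then act as the identity.

Consider a product of six spatial translates of $v$ or $z$, at least two of which are translates of $z$. By Young's inequality, its $L^1(J\times\mathbb R)$ norm is $O(X/N)$. The operator $P$, and $N^{-1}\partial_x$ on frequencies $\lesssim N$, are convolutions with kernels of bounded $L^1$ norm. Hence for $i=0,2$,
$$\|\partial_x^i(Pz)\,\partial_xG_1\|_{L^1_{t,x}}+\|\partial_x^iU\,\partial_xG_2\|_{L^1_{t,x}}\lesssim N^iX.\tag{6.5}$$

*Proof of (6.3).* We have $\frac d{dt}E(U)=\int(U_{xx}+U^5)G_x$. By Fourier support, $\int(v_{xx}+v^5)\partial_xG_1=0$. Bernstein's inequality gives $|U^5-v^5|\lesssim N^2|Pz|$ and $|U^5|\lesssim N^2|U|$. So (6.5) bounds all remaining terms.

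*Proof of (6.4).* Choose $\omega\sim\langle x\rangle^{-2}$ with $\hat\omega$ supported in $[-1,1]$. For example, convolve $\langle x\rangle^{-2}$ with a nonzero nonnegative Schwartz function having that Fourier support. In this proof $g^{(\lambda)}$ denotes $\lambda g(\lambda\,\cdot)$. For Schwartz $\psi$ and $\lambda\ge N$,
$$|\psi^{(N)}|\lesssim\omega^{(N)},\qquad|\psi^{(\lambda)}|*\omega^{(N)}\lesssim\omega^{(N)}.$$

Put $\varrho=\omega^{(N)}*U^2$, and let $w=S(t)f$ have frequency $\lambda\ge N$. Write $v$ and $U_x$ as convolutions of $U$, and $w$ as a convolution of $w_x$. Cauchy–Schwarz then gives
$$v^2\lesssim\varrho,\qquad\omega^{(N)}*U_x^2\lesssim N^2\varrho,\qquad\lambda^2\!\int\varrho w^2\lesssim\int\varrho w_x^2.$$

Let $\Phi=\int_{-\infty}^x\varrho$, so that $0\le\Phi\lesssim1$. From $(\partial_t+\partial_x^3)U^2=\partial_xj(U)-2UG_x$ we get
$$\Phi_t+\Phi_{xxx}\le CN^2\varrho+\alpha(t),\qquad\alpha(t)=2\|\omega^{(N)}*(UG_x)\|_{L^1_x}.$$
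By Fourier support, $\omega^{(N)}*(v\,\partial_xG_1)=0$. So (6.5) gives $\int_J\alpha\lesssim X$. Finally,
$$\frac d{dt}\int\Phi w^2=\int(\Phi_t+\Phi_{xxx})w^2-3\int\varrho w_x^2\le(CN^2-c\lambda^2)\int\varrho w^2+\alpha(t)\|f\|_2^2.$$
Choose $C_1$ large and integrate over $J$. ∎

### 6.3. Induction on the frequency

Let $K=32C_1$.

**Lemma 6.3.** *Suppose $X(N,J)+Z(N,J)\le L$ and $|J|\le(KN)^p$. Let $t_0\in J$. Then, with constants depending also on $L$ and $p$,*
$$\|u_\lambda\|_V\lesssim\|u_\lambda(t_0)\|_2+\sum_{\mu>\lambda/32}\mu^{-\sigma}\|u_\mu\|_V\qquad(\lambda\ge KN),\tag{6.6}$$
$$Z(KN,J)\lesssim N^{-\sigma}\big(\|u(t_0)\|_{\dot H^s}+Z(N,J)\big),\qquad X(KN,J)\lesssim Z(KN,J)^2.\tag{6.7}$$

*Proof.* Let $\mu\ge N$. By (6.1) and Lemma 6.1(a),
$$\|u_{\le N}\|_\infty^2\lesssim N^{1-2\sigma},\qquad\|u_{\le\mu}-u_{\le N}\|_{L^4_xL^\infty_t}\lesssim\mu^{1/4-\sigma}.$$
Combining these with (6.2) and (6.4) gives
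$$[u_{\le\mu}^4]_\nu\lesssim\nu^{-2}\mu^{1-2\sigma}\qquad(\nu\ge C_1N).\tag{6.8}$$
If also $\nu\ge\mu$, then $|J|\|u_{\le\mu}\|_\infty^4\lesssim\nu^{p+2}$, and Lemma 6.1(b) gives
$$\sup_y\|u_{\le\mu}(\cdot+y)^2\,u_\nu\|_{L^2_{t,x}}\lesssim\nu^{-1}\mu^{1/2-\sigma}(\log\nu)\|u_\nu\|_V.\tag{6.9}$$

Since $P_\lambda(u_{\le\lambda/32}^5)=0$,
$$P_\lambda(u^5)=P_\lambda\sum_{\mu>\lambda/32}\big(u_{\le\mu}^5-u_{\le\mu/2}^5\big).\tag{6.10}$$
The summand is $O(W_\mu|u_\mu|)$, where $W_\mu=u_{\le\mu}^4+u_{\le\mu/2}^4$.

Let $a$ be an atom of frequency $\lambda\ge KN$. Then $(2\lambda)^{-1}\partial_xP_\lambda a$ is also an atom. By (6.8) and (6.9),
$$\Big|\int_J\!\int a\,\partial_xP_\lambda(u^5)\Big|\lesssim\sum_{\mu>\lambda/32}\|W_\mu^{1/2}\partial_xP_\lambda a\|_{L^2_{t,x}}\|W_\mu^{1/2}u_\mu\|_{L^2_{t,x}}\lesssim\sum_{\mu>\lambda/32}\mu^{-2\sigma}(\log\mu)\|u_\mu\|_V.$$
Lemma 6.1(c) now gives (6.6). Multiplying by $\lambda^\sigma$ and summing gives the first bound in (6.7).

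For the second, put $N'=KN$. By (6.9) and Lemma 6.1(a),
$$\sup_y\|u_{\le N'}(\cdot+y)^2u_{>N'}\|_{L^2_{t,x}}\lesssim N'^{-1/2}Z(N',J),\qquad\|u_{>N'}\|_{L^6_{t,x}}\lesssim N'^{-1/6}Z(N',J).$$
Since $Z(N',J)\le L$, the bound follows. ∎

**Proposition 6.4.** *For every integer $q\ge1$ there is $N_q$ such that $X(N,J)+Z(N,J)\le1$ whenever $N\ge N_q$ is a power of $K$ and $|J|\le N^q$.*

*Proof.* Take $p=q+1$ and $L=K^p$. Let $N_0$ be a large power of $K$, and let $0<\tau\le1$ be small depending on $N_0$. We show by induction on $n$ that
$$X(N,J)+Z(N,J)\le1\qquad\text{for }N=K^nN_0,\quad|J|\le L^n\tau.$$

Let $n=0$. The $H^s$ local theory and (6.10) give $\|P_\lambda(u^5)\|_{L^1_xL^2_t}\lesssim\lambda^{-s}$. Atoms satisfy $\|a_x\|_{L^\infty_xL^2_t}\lesssim1$, so Lemma 6.1(c) gives $\|u_\lambda\|_V\lesssim\lambda^{-s}$. Hence
$$Z(N_0,J)+N_0\|u_{>N_0}\|_{L^6_{t,x}}^6\lesssim N_0^{-\sigma}.$$
The remaining part of $X(N_0,J)$ is $O(N_0^3\tau)$ by Bernstein's inequality. This proves the case $n=0$.

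For the inductive step, let $N=K^nN_0$ and $|J|\le L^{n+1}\tau\le(KN)^p$. Splitting $J$ into $L$ equal pieces gives $X(N,J)+Z(N,J)\le L$. By (6.7),
$$X(KN,J)+Z(KN,J)\le C(s,q)N_0^{-\sigma}\le1,$$
provided $N_0$ was chosen large enough.

Finally, $L^n\tau=\tau(N/N_0)^{q+1}\ge N^q$ for large $N$. ∎

### 6.4. The a priori bound

**Proposition 6.5.** *Let $m<M(Q)$ and let $q\ge1$ be an integer. There is $\varepsilon_0(s,m,q)>0$ with the following property. If $u$ is smooth, $M(u)\le m$ and $\|u(0)\|_{\dot H^s}\le\varepsilon\le\varepsilon_0$, then $\|u(t)\|_{\dot H^s}\le1$ for $0\le t\le\varepsilon^{-q}$.*

*Proof.* Suppose (6.1) holds on $J=[0,T]$ with $T\le\varepsilon^{-q}$. By continuity it suffices to improve (6.1). Constants may now depend on $m$ and $q$.

Let $N_*$ be the least power of $K$ with $N_*\ge\varepsilon^{-1/2}$. Then $|J|\le N_*^{2q}$. By Proposition 6.4, Lemma 6.3 applies with $L=1$ at every power of $K$ that is at least $N_*$.

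Iterate (6.7) with $t_0=0$ a total of $\lceil2/\sigma\rceil$ times. We reach $N\sim\varepsilon^{-1/2}$ with
$$Z(N,J)\lesssim\varepsilon+N_*^{-2}\lesssim\varepsilon,\qquad X(KN,J)\lesssim\varepsilon^2.$$

*Low frequencies.* Put $U=u_{\le32KN}$. Then $M(U)\le m$ and $E(U(0))\lesssim N^2\varepsilon^2$. By (6.3) and (1.2),
$$\|U_x(t)\|_2^2\lesssim N^2\varepsilon^2\lesssim\varepsilon.$$
Interpolation with the mass gives $\|U(t)\|_{\dot H^s}\lesssim\varepsilon^{s/2}$ on $J$.

*High frequencies.* Let $\Gamma^2=\sum_{\lambda\ge KN}\lambda^{2s}\|u_\lambda\|_V^2$, which is finite because $u$ is smooth. By (6.6) and Young's convolution inequality,
$$\Gamma\lesssim\varepsilon+N^{-\sigma}\big(\Gamma+N^sZ(N,J)\big).$$
For small $\varepsilon$ we absorb $\Gamma$ and obtain $\Gamma\lesssim N^s\varepsilon\lesssim\varepsilon^{1/2}$.

Thus $\|u(t)\|_{\dot H^s}\lesssim\varepsilon^{s/2}$ on $J$. This improves (6.1) if $\varepsilon_0$ is small. ∎

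*Proof of Theorem B.* Let $u_0\in H^s$ have mass $m<M(Q)$. Put $\Lambda=1+\|u_0\|_{H^s}$, and let $T\ge1$ and $q>3/s$. Let $u^n$ be the smooth global solution with datum $P_{\le2^n}u_0$.

The rescaled solution $\kappa^{-1/2}u^n(t/\kappa^3,x/\kappa)$ has initial $\dot H^s$ norm at most $\varepsilon=\Lambda\kappa^{-s}$. Choose $\kappa=C(s,m,q,\Lambda)\,T^{1/(sq-3)}$ so that $\varepsilon\le\varepsilon_0$ and $\kappa^3T\le\varepsilon^{-q}$. Proposition 6.5 gives
$$\sup_{0\le t\le T}\|u^n(t)\|_{\dot H^s}\le\kappa^s\lesssim T^{s/(sq-3)},$$
uniformly in $n$.

The bound passes to $u$ on the part of $[0,T]$ where it exists. The local existence time depends only on the $H^s$ norm, so $u$ exists on all of $[0,T]$. Negative times follow from the symmetry $u(-t,-x)$. Uniqueness and continuous dependence come from the local theory. Since $q$ is arbitrary, the growth bound follows. ∎
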